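\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\val}{\operatorname{val}}
\newcommand{\mesh}{\operatorname{mesh}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\sD}{{\mathsf D}}
\begin{document}

\title{Banach limits without non-measurable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 03E35; Secondary 03E25, 28A05, 46B80}

\begin{abstract}
We prove that, relative to an inaccessible cardinal, ZF+DC is consistent with the conjunction of the following two statements:
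\begin{itemize}
\item every set of reals is Lebesgue measurable;
\item there is a finitely additive probability measure, defined on all subsets of $\omega$, which vanishes on finite sets.
\end{itemize}
Thus Sierpi\'nski's construction of a non-measurable set from a two-valued measure on $\omega$ has no counterpart for real-valued measures, and a Banach limit does not yield a non-measurable set.

The model is a $\sigma$-closed extension of Solovay's model. The conditions are built from filters on the positive part of the unit sphere of $\ell_1$ along which every Lipschitz map into Hilbert space converges. Unlike free ultrafilters on $\omega$, such filters still determine all the relevant limits after a random real is added.
\end{abstract}

\maketitle

\section{Introduction}

We compare two classical consequences of the axiom of choice: the existence of a Lebesgue non-measurable set, and the existence of the following object.

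\begin{definition}
A \emph{diffuse measure} is a finitely additive function $m:\mathcal P(\omega)\to[0,1]$ such that $m(\omega)=1$ and $m(\{t\})=0$ for all $t<\omega$.
\end{definition}

In ZF+DC, there is a diffuse measure if and only if there is a Banach limit, if and only if $(\ell_\infty)^*\neq\ell_1$. Sierpi\'nski \cite{Si} showed in 1938 that a two-valued diffuse measure, that is, a free ultrafilter, gives a non-measurable set. An arbitrary diffuse measure gives a set without the Baire property (Solovay \cite{So}, Pincus \cite{Pi}; see Blackadar and Farah \cite{BF} for related facts on states of $C^*$-algebras). This is why there is none in Solovay's model. It leaves the following question, which to our knowledge has remained open.
\begin{enumerate}
\item[$(\circledast)$] Does ZF+DC prove that if there is a diffuse measure, then there is a Lebesgue non-measurable set?
\end{enumerate}

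There was evidence on both sides. Diffuse measures are usually obtained from the Hahn--Banach theorem. Pincus and Solovay \cite{PS} showed that this theorem does not give a free ultrafilter, even with DC. Nevertheless it gives a non-measurable set (Foreman and Wehrung \cite{FW}) and the Banach--Tarski paradox (Pawlikowski \cite{Pa}). These arguments choose measures on continuum many orbits at once, and they do not apply to a single measure on $\omega$.

On the other side, Mokobodzki (see \cite{Me}) and Christensen \cite{Ch} constructed, under CH, diffuse measures which are universally measurable as functions on $2^\omega$. By Larson \cite{La}, this cannot be done in ZFC for Mokobodzki's medial limits. Such constructions control the function $m$ itself, but not the sets that can be defined from it by quantifying over the reals. Shelah \cite{Sh85} built a model in which all sets are measurable and some set lacks the Baire property, and Larson and Zapletal \cite{LZ} obtained such a model by balanced forcing. More recently Zapletal \cite{Za} showed that DC and the prime ideal theorem do not give a Vitali set; his model has other non-measurable sets, by Sierpi\'nski's theorem.

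In the fourth section we answer $(\circledast)$ in the negative (Theorem \ref{main}). We use an inaccessible cardinal, and by Shelah \cite{Sh84} this is necessary.
\medskip

Let us describe the method. A free ultrafilter on $\omega$ does not decide a random subset of $\omega$. We replace $\omega$ with the space $\Delta$ of finitely supported probability vectors, with the $\ell_1$-metric, and look for filters along which every Lipschitz map from $\Delta$ to Hilbert space converges in norm. A random name for a real Lipschitz function is such a map, so these filters decide all real Lipschitz functions of a random extension. The limits of the linear functions give a diffuse measure.

The difficulty is to arrange that the filters can be refined again and again, and that mutually generic refinements are compatible. Convex hulls of block sequences would be the natural conditions, but Lipschitz functions need not stabilize on them, by the distortion theorem of Odell and Schlumprecht \cite{OS}. We show that they do stabilize after composition with a fixed transfinite sequence of averaging operations (Lemma \ref{diamond} and Proposition \ref{key}).

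Several ingredients are borrowed. The use of mutual genericity in Lemma \ref{balance} is the method of balanced conditions of \cite{LZ}. Lemma \ref{stack}(1) is a form of the Eilenberg swindle, and the choice of the sequence in Proposition \ref{key} follows the pattern of the Galvin--Glazer proof of Hindman's theorem (see \cite{HS}). Evaluating a tree by downward induction with non-additive averages, and paying for each refinement with one unit of a norm that tends to infinity, are devices of creature forcing; compare Ros{\l}anowski and Shelah \cite{RS}.

The general theory of the averaging operations is in the first section, and the particular sequence that we need is constructed in the second. The forcing is defined in the third section.
\medskip

\noindent{\bf Notation:}\quad In forcing, $q\le p$ means that $q$ is the stronger condition.
\begin{enumerate}
\item For a set $Y$, $\Delta(Y)$ is the set of finitely supported probability vectors on $Y$ with rational entries, with the $\ell_1$-metric, and $\Delta=\Delta(\omega)$. Convex combinations always have rational coefficients. Every Lipschitz map on $\Delta(Y)$ is bounded.
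\item The second coordinate of a pair in $Y\times\omega$ is its \emph{label}. For $b\in\Delta(Y\times\omega)$ we put
\[\mesh(b)=\max_t b(Y\times\{t\}),\qquad Q(b)=\sum_t b(Y\times\{t\})^2\le\mesh(b).\]
We identify $\Delta(\{y\}\times\omega)$ with $\Delta$.
\item The ground model is $L$, and $\kappa$ is inaccessible in $L$. We fix a filter $\Gamma\subseteq\Col(\omega,{<}\kappa)$ generic over $L$, and let $W=L(\bR)^{L[\Gamma]}$.
\end{enumerate}

We recall the standard facts about this model, due to Solovay \cite{So}.
\begin{enumerate}
\item[(S1)] $W$ satisfies ZF+DC+``every set of reals is Lebesgue measurable''. Each element of $W$ is definable in $W$ from a real and ordinals. Each countable sequence of ordinals in $L[\Gamma]$ belongs to $L[x]$ for some real $x$.
\item[(S2)] If $x,y\in W$ are reals, then $\kappa$ is inaccessible in $L[x]$, and $y\in L[x][H]$ for some $\gamma<\kappa$ and some $H\in W$ which is $\Col(\omega,\gamma)$-generic over $L[x]$. Every such $L[x][H]$ has the form $L[x']$ for a real $x'$.
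\item[(S3)] $L[\Gamma]$ is a $\Col(\omega,{<}\kappa)$-generic extension of each $L[x]$, $x\in W$ a real. So a statement with parameters in $L[x]$ holds in $W$ if and only if, over $L[x]$, the trivial condition forces it to hold in $L(\bR)$.
\end{enumerate}

\section{Averaging Programs}

In this section we work in an arbitrary generic extension of $L$. The ordinals $\xi<\kappa$ will be called \emph{ports}. Let $Y_\xi=\xi$ if $\xi$ is a limit ordinal of uncountable cofinality in $L$, and let $Y_\xi=\{0\}$ otherwise. Put $X_\xi=\Delta(Y_\xi\times\omega)$. In the second case $X_\xi=\Delta$.

\begin{definition}\label{gauge}
\begin{enumerate}
\item A \emph{gauge} on $X_\xi$ is a set $I$ of non-negative Lipschitz functions on $X_\xi$ such that
\begin{enumerate}
\item[(a)] every finite sum of members of $I$ has infimum $0$;
\item[(b)] $\mesh\in I$, and if $Y_\xi=\xi>1$, then $I$ contains the functions $b\mapsto b(\alpha\times\omega)$ for $\alpha<\xi$.
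\end{enumerate}
Limits \emph{along $I$} are limits along the filter generated by the sets $\{g<\varepsilon\}$, where $g\in I$ and $\varepsilon>0$.
\item A gauge $I'$ \emph{refines} $I$ if each $g\in I$ tends to $0$ along $I'$.
\item $I$ is \emph{complete} if every real Lipschitz function converges along $I$. It is \emph{strong} if every Lipschitz map into $\ell_2$ converges in norm along $I$.
\item A \emph{source} $\sigma$ assigns a gauge $\sigma(\xi,t)$ on $X_\xi$ to each port $\xi$ and label $t$. It is complete if all these gauges are complete. A source $\sigma'$ \emph{refines $\sigma$ at $t$} if $\sigma'(\xi,t)$ refines $\sigma(\xi,t)$ for every $\xi$.
\end{enumerate}
\end{definition}

The functions listed in (b) are convex. Every gauge is contained in a complete one: extend its filter to an ultrafilter, and take all non-negative Lipschitz functions with limit $0$.

The reader may think of the next definition as a procedure which takes a probability vector and repeatedly replaces one of its atoms with a much finer vector.

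\begin{definition}\label{program}
\begin{enumerate}
\item A \emph{program} is a well-ordered set of \emph{colours}, in which a non-empty initial segment is declared \emph{terminal}, and every other colour $c$ carries an instruction of one of two kinds:
\begin{itemize}
\item a \emph{move}, given by vectors $\nu_t\in\Delta(\{c':c'<c\})$ for $t<\omega$;
\item a \emph{draw}, given by a port $\xi$ and a map $f:Y_\xi\times\omega\to\{c':c'<c\}$.
\end{itemize}
A \emph{word} is a program with exactly one terminal colour (its \emph{exit}) and with a largest colour (its \emph{entry}).
\item A \emph{configuration} is an element of $\Delta(\mathrm{colours}\times\omega)$. For $b\in\Delta$, we write $b@c$ for the copy of $b$ on $\{c\}\times\omega$.
\item Let $c$ be non-terminal and $t<\omega$. The \emph{step at $(c,t)$} is given by linear maps which fix all unit vectors except the one at $(c,t)$. For a move there is one map $T$; it sends this unit vector to $\nu_t$, placed on the label $t$. For a draw there is a map $T_b$ for each $b\in X_\xi$; it sends the unit vector to the image of $b$ under $(\alpha,t')\mapsto(f(\alpha,t'),t')$.
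\item Let $\sigma$ be a source and let $G$ be a real Lipschitz function on the configurations supported on terminal colours. For these configurations put $\val_G(\rho)=G(\rho)$. For any other $\rho$, let $c$ be the largest colour in its support and let $t$ be least with $\rho(c,t)>0$. We call $(c,t)$ the \emph{active pair} of $\rho$. Using the step at $(c,t)$, put
\[\val_G(\rho)=\val_G(T\rho)\qquad\mbox{or}\qquad \val_G(\rho)=\limsup_{b}\val_G(T_b\rho),\]
the upper limit being taken along $\sigma(\xi,t)$. We write $\val^\sigma_G$ when the source has to be shown.
\item For a word $w$ and $b\in\Delta$ we let $(wG)(b)=\val_G(b@\mathrm{entry})$.
\end{enumerate}
\end{definition}

The \emph{rank} of $\rho$ is the pair consisting of its largest colour and the number of atoms of that colour. The step at the active pair lowers the rank lexicographically, so the recursion in (4) is well founded. Gauges, refinement and the values $\val^\sigma_G(\rho)$ are absolute between transitive models. Being complete or strong is not.

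\begin{proposition}\label{basic}
\begin{enumerate}
\item The functional $G\mapsto\val_G(\rho)$ is monotone, subadditive and positively homogeneous, and $\inf G\le\val_G(\rho)\le\sup G$. It does not increase when the source is refined at all labels.
\item If $\val_g(\rho)=0$ for all $g$ in a gauge $I$, then $\val_G(\rho)=0$ for every non-negative Lipschitz $G$ which tends to $0$ along $I$.
\item If $G$ is $\Lambda$-Lipschitz, then so is $\val_G$.
\item If the source is complete, then all upper limits in \ref{program}(4) are limits, $\val_G$ is linear in $G$, and $\val_{|G|}=|\val_G|$.
\item Let $B$ be an interval of colours with least element $c_0$, such that all its other colours are non-terminal and their instructions lead into $B$. Regard $B$ as a program with the single terminal colour $c_0$. If $\rho_0$ is a non-negative vector of mass $1-\tau$ on colours $\le c_0$, and $\rho$ is a configuration of $B$, then
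\[\val_G(\rho_0+\tau\rho)=\val^B_{G'}(\rho),\qquad\mbox{where }\ G'(b)=\val_G(\rho_0+\tau\, b@c_0).\]
\end{enumerate}
\end{proposition}

\begin{proof}
Clauses (1) and (5) follow by induction on the rank. In (2), for each $\varepsilon>0$ there are $g_1,\dots,g_n\in I$ and $R>0$ with $G\le\varepsilon+R\sum_i g_i$, and (1) applies.

For (3), let $\rho,\rho'$ be configurations and use induction on the rank of $(\rho+\rho')/2$. Let $(c,t)$ be its active pair. The recursion formula with the step at $(c,t)$ holds for $\rho$: either $(c,t)$ is active for $\rho$, or $\rho(c,t)=0$ and the step does not change $\rho$. The same is true of $\rho'$. The maps $T$ and $T_b$ are contractions for the $\ell_1$-norm, so the inductive hypothesis gives the inequality.

By (3), the function $b\mapsto\val_G(T_b\rho)$ is Lipschitz. So it converges along a complete gauge, and (4) follows by induction.
\end{proof}

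If the source is complete and $G$ is a Lipschitz map into a Hilbert space, we define $\val_G(\rho)$ by $\langle\val_G(\rho),h\rangle=\val_{\langle G,h\rangle}(\rho)$. This is the same recursion, with weak limits at the draws. Clauses (3) and (5) remain true, and $\|\val_G\|\le\val_{\|G\|}$.

\begin{lemma}\label{variance}
Assume that the source is complete, $G$ is a $1$-Lipschitz map into $\ell_2$, and $z\in\ell_2$. Then for every configuration $\rho$,
\[\val_{\|G-z\|^2}(\rho)\le\|\val_G(\rho)-z\|^2+4Q(\rho).\]
\end{lemma}

\begin{proof}
We use induction on the rank. The terminal case is trivial, and a move does not change $Q$. Suppose that the active pair carries a draw and has weight $\tau$. The vectors $\val_G(T_b\rho)$ are within $2\tau$ of each other, and they tend weakly to $\val_G(\rho)$. Hence
\begin{align*}
\lim_b\|\val_G(T_b\rho)-z\|^2&=\|\val_G(\rho)-z\|^2+\lim_b\|\val_G(T_b\rho)-\val_G(\rho)\|^2\\
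&\le\|\val_G(\rho)-z\|^2+4\tau^2.
\end{align*}
Removing the active atom lowers $Q$ by at least $\tau^2$. Inserting $\tau b$ raises it by at most $3\mesh(b)$. So $\limsup_bQ(T_b\rho)\le Q(\rho)-\tau^2$. Now apply the inductive hypothesis to $T_b\rho$ and pass to the limit.
\end{proof}

\begin{lemma}\label{compare}
Let $w$ be a word, and let $\val=\val^\sigma_G$ and $\val'=\val^{\sigma'}_{G'}$ be two real value functions for $w$. Let $c_0$ be a colour and let $Z$ be a set of pairs with colours $\ge c_0$, containing some pair $(c_0,n)$. Assume that for every $(c,t)\in Z$ with $c>c_0$:
\begin{enumerate}
\item[(i)] $\sigma'$ refines $\sigma$ at $t$;
\item[(ii)] the mass sent outside $Z$ by the step at $(c,t)$ is zero for a move, and tends to zero along $\sigma(\xi,t)$ for a draw from the port $\xi$.
\end{enumerate}
If $\val'\le\val$ on the configurations supported on $Z\cap(\{c_0\}\times\omega)$, then $\val'\le\val$ on all configurations supported on $Z$.
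\end{lemma}

\begin{proof}
We use induction on the rank, and only a draw needs attention. Let $\rho_b$ be $T_b\rho$ with its mass outside $Z$ transferred to $(c_0,n)$. Then $\rho_b$ is supported on $Z$, its rank is lower than that of $\rho$, and $\|\rho_b-T_b\rho\|\to0$. By \ref{basic}(3),
\[\val'(\rho)=\limsup_{\sigma'(\xi,t)}\val'(\rho_b)\le\limsup_{\sigma(\xi,t)}\val(\rho_b)=\val(\rho).\qedhere\]
\end{proof}

\begin{definition}
Let $I$ be a gauge on $\Delta$ and $J$ a gauge on $X_\xi$. For a real Lipschitz function $g$ on $X_\xi$ let
\[[I,J]g=\limsup_\nu\ \limsup_{b_1}\cdots\limsup_{b_n}\ g\Big(\sum_{i=1}^n\nu(t_i)b_i\Big),\]
where $\nu$ runs along $I$, its support is $t_1<\dots<t_n$, and each $b_i$ runs along $J$. Let $I\star J$ be the set of all non-negative Lipschitz $g$ with $[I,J]g=0$.
\end{definition}

This is the value, on a single atom, of a program with terminal colours $Y_\xi$ and two draws, the first using $I$ and the second using $J$. So \ref{basic} and \ref{variance} apply to it.

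\begin{lemma}\label{star}
\begin{enumerate}
\item If a convex Lipschitz function $g\ge0$ tends to $0$ along $J$, then $g\in I\star J$. The set $I\star J$ is a gauge.
\item If $I$ and $J$ are complete, then so is $I\star J$.
\item If $I$ is strong and $J$ is complete, then $I\star J$ is strong.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use $g(\sum\nu(t_i)b_i)\le\sum\nu(t_i)g(b_i)$ and \ref{basic}(1). For (2), note that $|g-[I,J]g|\in I\star J$ for every real Lipschitz $g$, by \ref{basic}(4).

For (3), let $G:X_\xi\to\ell_2$ be $1$-Lipschitz, and let $G^*(\nu)$ be the iterated weak limit over $b_1,\dots,b_n$. The map $G^*$ is Lipschitz, so it has a norm limit $z$ along $I$. By \ref{variance},
\[[I,J]\|G-z\|^2\le\lim_\nu\big(\|G^*(\nu)-z\|^2+4Q(\nu)\big)=0.\qedhere\]
\end{proof}

\begin{definition}\label{words}
We use the following operations on words.
\begin{enumerate}
\item If $X_\xi=\Delta$, then $\sD_\xi$ is the word with two colours whose entry draws from the port $\xi$.
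\item The word $vw$ is obtained by putting $v$ above $w$ and identifying the exit of $v$ with the entry of $w$. So $v$ is executed first, and $(vw)G=v(wG)$ by \ref{basic}(5).
\item The word $\widehat w$ consists of $\omega$ copies of $w$, one above another, with a new entry on top. Its exit is called \emph{level $0$}. For $n\ge1$, the $n$-th copy has level $n-1$ as its exit, and its entry is called \emph{level $n$}. The new entry moves an atom with label $t$ in equal parts to the levels $t+1,\dots,2t+1$. We let $w^\omega=\sD_0\widehat w$.
\item For rational $\eta\in[0,1]$, the word $w[\eta]$ is $w$ with a new entry, which moves the fraction $\eta$ of each atom to the old entry and the rest to the exit.
\end{enumerate}
An equation between words will mean that they induce the same operator on Lipschitz functions, for the source under discussion.
\end{definition}

As in \ref{star}(1), if a convex Lipschitz function $g\ge0$ tends to $0$ along each $\sigma(\xi,t)$, then $\sD_\xi g=0$.

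A \emph{context} is a finitely supported non-negative rational vector $a$ on $\omega$ of mass $|a|\le1$. For a map $V$ on $\Delta$ we put
\[V_a(b)=V\big(a+(1-|a|)b\big).\]
We write $G\approx G'$ if $\|G(b)-G'(b)\|\to0$ as $\mesh(b)\to0$.

\begin{lemma}\label{stack}
Assume that the source is complete, $w$ is a word and $G:\Delta\to\ell_2$ is Lipschitz.
\begin{enumerate}
\item $\widehat w\,wG\approx\widehat w\,G$. Consequently $w^\omega w=w^\omega$.
\item For every context $a$ there is a Lipschitz map $G'$ with $(\widehat w\,G)_a\approx\widehat w\,wG'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Values refer to $\widehat w$. Let $b^+$ be the result of applying the entry move to all atoms of $b$, and let $\sh$ raise all levels by one. Then
\[\|\sh b^+-b^+\|=\sum_t\frac{2b(t)}{t+1},\]
which tends to $0$ with $\mesh(b)$. We have $(\widehat w\,G)(b)=\val_G(b^+)$ and $(\widehat w\,wG)(b)=\val_G(\sh b^+)$. So (1) follows from \ref{basic}(2,3) and $\sD_0\mesh=0$.

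For (2), take a level $N$ above all levels used by $a^+$, let $\tau=1-|a|$, and let $G'(b)=\val_G(a^++\tau\,b@N)$. The colours from level $N$ upwards, without the entry, are a copy of those from level $0$ upwards. By \ref{basic}(5),
\[(\widehat w\,G')(b)=\val_G(a^++\tau\sh^Nb^+),\qquad\mbox{while}\qquad(\widehat w\,G)_a(b)=\val_G(a^++\tau b^+).\]
Hence $(\widehat w\,G)_a\approx\widehat w\,G'\approx\widehat w\,wG'$.
\end{proof}

\section{Erasing the Input}

We now construct, in $L$, one sequence of words $\langle u_\xi:\xi<\kappa\rangle$ which will serve in all small generic extensions. The aim is that, for a suitably chosen source, $u_\xi F$ should eventually be constant for every Lipschitz map $F$.

\begin{definition}
For a word $u$ and rational $\eta\in[0,1]$, let $u^{\langle\eta\rangle}=u\;u[\eta]\;\widehat u$. We say that $u$ is \emph{absorbing} for a complete source if
\[u^{\langle\eta\rangle}u=u\qquad\mbox{for all rational }\eta\in[0,1].\]
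\end{definition}

It suffices to check these equations on real functions. They then hold for maps into $\ell_2$.

\begin{proposition}\label{key}
Assume that:
\begin{enumerate}
\item[(i)] $u$ is absorbing for a complete source;
\item[(ii)] $I$ is a countable gauge on $\Delta$, and $ug=0$ for all $g\in I$;
\item[(iii)] $G:\Delta\to\ell_2$ is Lipschitz and $V=\widehat u\,G$.
\end{enumerate}
Then there are $z\in\ell_2$ and $\varphi_k\in\Delta$ (for $k<\omega$) such that $g(\varphi_k)\to0$ for every $g\in I$, and
\[\lim_{k\to\infty}\ \sup\{\|V(b)-z\|:b\in K_k\}=0,\]
where $K_k$ is the convex hull of $\{\varphi_i:i>k\}$.
\end{proposition}

\begin{proof}
We may assume that $G$ is $1$-Lipschitz.

\begin{claim}\label{indep}
For every context $a$ and rational $\eta\in[0,1]$ we have $u\,u[\eta]V_a=uV_a$.
\end{claim}

\begin{proof}[Proof of the claim]
By \ref{stack}(2), $V_a\approx\widehat u\,uG'$ for some $G'$ which does not depend on $\eta$. Since $u\mesh=0$ and $\mesh$ is convex, we have $u[\eta]\mesh\le\mesh$, and so $u\,u[\eta]\mesh=0$. By \ref{basic}(2), the word $u\,u[\eta]$ takes the same value on $\approx$-equivalent maps. Hence
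\[u\,u[\eta]V_a=u\,u[\eta]\,\widehat u\,uG'=u^{\langle\eta\rangle}uG'=uG'.\]
The right side does not depend on $\eta$, and $u[0]$ is the identity operator.
\end{proof}

Put $\Phi(a,b)=(uV_a)(b)$. This map is $2$-Lipschitz in $a$, and $\Phi(a,b)=V(a)$ if $|a|=1$. If $0\le\tau\le1-|a|$ is rational and $(1-\eta)(1-|a|)=\tau$, then by \ref{basic}(5)
\[(u[\eta]V_a)(b)=\Phi(a+\tau b,b).\]
So the map $G_{a,\tau}(b)=\Phi(a+\tau b,b)$ is $1$-Lipschitz, and by Claim \ref{indep}
\begin{equation}\label{harm}
(uG_{a,\tau})(b)=\Phi(a,b).
\end{equation}

Let $\Sigma_k$ be the set of non-negative rational tuples $\bar\tau=(\tau_1,\dots,\tau_{k+1})$ with sum at most $1$. Fix a finite $2^{-k}$-net $\Sigma'_k\subseteq\Sigma_k$ for the $\ell_1$-metric. Let $I=\{g_i:i<\omega\}$. We choose $\varphi_k$ inductively so that
\begin{enumerate}
\item[$(\alpha)$] $8|\Sigma'_k|\mesh(\varphi_k)\le4^{-k}$, and $g_i(\varphi_k)\le2^{-k}$ for $i<k$;
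\item[$(\beta)$] if $\bar\tau\in\Sigma'_k$ and $a=\sum_{i=1}^k\tau_i\varphi_i$, then
\[\|\Phi(a+\tau_{k+1}\varphi_{k+1},\varphi_{k+1})-\Phi(a,\varphi_k)\|\le2^{-k}.\]
\end{enumerate}
Any $\varphi_0$ of small enough mesh will do. Given $\varphi_0,\dots,\varphi_k$, let
\[f=\sum_{\bar\tau\in\Sigma'_k}\|G_{a,\tau_{k+1}}-\Phi(a,\varphi_k)\|^2,\qquad h=\mesh+\sum_{i\le k}g_i,\]
where $a$ depends on $\bar\tau$ as in $(\beta)$. By \eqref{harm}, Lemma \ref{variance} and $(\alpha)$, we have $(uf)(\varphi_k)\le4^{-k}/2$. Also $uh=0$. So $\inf(f+Rh)\le4^{-k}/2$ for every $R>0$. Take $R$ large, and take $\varphi_{k+1}$ at which $f+Rh<4^{-k}$. This gives $(\beta)$, and $(\alpha)$ for $k+1$.

As $\Phi$ is $2$-Lipschitz in its first variable, $(\beta)$ holds for all $\bar\tau\in\Sigma_k$ with the bound $5\cdot2^{-k}$. Taking $\bar\tau=0$, we see that $\Phi(0,\varphi_k)$ converges to some $z$, and $\|\Phi(0,\varphi_k)-z\|\le10\cdot2^{-k}$. Now let $b=\sum_{i=k+1}^n\tau_i\varphi_i\in K_k$. Adding the summands one at a time, we get
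\[\|\Phi(b,\varphi_n)-\Phi(0,\varphi_k)\|\le10\cdot2^{-k}.\]
Since $\Phi(b,\varphi_n)=V(b)$, we conclude that $\|V(b)-z\|\le20\cdot2^{-k}$.
\end{proof}

It remains to produce absorbing words. Work in $L$, and let $S$ be the set of $\delta<\kappa$ of cofinality $\omega$. By Jensen's $\diamondsuit_\kappa(S)$ \cite{Je}, there are functions $f_\delta:\delta\to L_\kappa$ (for $\delta\in S$) such that every $f:\kappa\to L_\kappa$ satisfies $f{\restriction}\delta=f_\delta$ for stationarily many $\delta\in S$. All choices here and in the next definition are the $<_L$-least ones.

\begin{definition}\label{master}
We define words $u_\xi$ by induction on $\xi<\kappa$. Each of them is an initial segment of the later ones. The word $u_\xi$ uses only ports $\le\xi$, and only ports $<\xi$ if $\xi\in S$.
\begin{enumerate}
\item $u_0=\sD_0$.
\item For limit $\lambda$, the word $u_\lambda$ is $\bigcup_{\alpha<\lambda}u_\alpha$ with a new entry. If $\lambda\in S$, fix an increasing sequence $\langle\lambda_t:t<\omega\rangle$ cofinal in $\lambda$; the entry draws from the port $0$ and sends the label $t$ to the entry of $u_{\lambda_t}$. If $\lambda\notin S$, the entry draws from the port $\lambda$ and sends $(\alpha,t)$ to the entry of $u_\alpha$.
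\item Suppose that $\delta\in S$ and $f_\delta(\xi)=(\gamma,s,\dot\sigma_\xi)$ for all $\xi<\delta$, where $s\in\Col(\omega,\gamma)$ forces that $\langle\dot\sigma_\xi:\xi<\delta\rangle$ is a complete source restricted to the ports below $\delta$. Pick $s_\delta\le s$ which forces, for this source, either that $u_\delta$ is absorbing, or that $u_\delta^{\langle\eta\rangle}u_\delta\neq u_\delta$ for one particular $\eta$. In the second case we call $\delta$ \emph{correcting} and put
\[u_{\delta+1}=\big(u_\delta^{\langle\eta\rangle}\big)^\omega\,u_\delta.\]
\item Every $\xi$ which is not correcting is called \emph{erasing}, and for it we put
\[u_{\xi+1}=\sD_{\xi+1}\,\widehat{u_\xi}\,u_\xi.\]
\end{enumerate}
\end{definition}

Note that the entry of every $u_\xi$ carries a draw.

\begin{lemma}\label{persist}
Let $\alpha<\beta<\kappa$ and let $\sigma$ be a source, in any generic extension of $L$.
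\begin{enumerate}
\item If $u_\alpha G=u_\alpha G'$, then $u_\beta G=u_\beta G'$. In particular, if $u_\alpha G$ is constant, then $u_\beta G$ is the same constant.
\item If $g\ge0$, $u_\alpha g=0$ for $\sigma$, and $\sigma'$ refines $\sigma$ at all labels $t\ge n$, then $u_\beta g=0$ for $\sigma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_\alpha$ be the entry of $u_\alpha$. The only instructions above $c_\alpha$ which can send mass below $c_\alpha$ are the entries of the words $u_\lambda$ for limit $\lambda>\alpha$. That mass tends to zero by \ref{gauge}(1b). So (1) follows from Lemma \ref{compare}, applied in both directions with $Z=\{(c,t):c\ge c_\alpha\}$.

For (2), note that moves preserve labels, and that a draw puts mass at most $n\cdot\mesh(b)$ on labels below $n$. Apply \ref{compare} to $u_\alpha$, with $c_0$ the exit and $Z$ the set of pairs with labels $\ge n$. It shows that, for $\sigma'$, the function $u_\alpha g$ vanishes on the vectors supported on $[n,\omega)$. Now apply \ref{compare} to $u_\beta$, with both sources equal to $\sigma'$, with $G=0$, $G'=g$, $c_0=c_\alpha$, and
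\[Z=\{(c,t):c\ge c_\alpha,\ t\ge n\}\cup(\{c_\beta\}\times\omega).\qedhere\]
\end{proof}

\begin{lemma}\label{diamond}
Let $\gamma<\kappa$ and let $H\subseteq\Col(\omega,\gamma)$ be generic over $L$. In $L[H]$, for every complete source there are unboundedly many erasing $\delta\in S$ such that $u_\delta$ is absorbing.
\end{lemma}

\begin{proof}
Fix the source $\sigma$. On the set of real Lipschitz functions on $\Delta$, let $E_\xi$ be the equivalence relation $u_\xi G=u_\xi G'$. By \ref{persist}(1) these relations increase with $\xi$. In $L[H]$ the cardinal $\kappa$ is regular and larger than the continuum, so they are eventually constant.

Choose in $L$ a sequence of names $\dot\sigma_\xi\in L_\kappa$ for $\sigma(\xi,\cdot)$, and $s^*\in H$ forcing that they form a complete source. Let $B\in L$ be the set of $\delta\in S$ such that, for some $s\le s^*$, we have $f_\delta(\xi)=(\gamma,s,\dot\sigma_\xi)$ for all $\xi<\delta$. Every $s\le s^*$ is guessed unboundedly often. So for each $\beta<\kappa$ the set $\{s_\delta:\beta<\delta\in B\}$ is dense below $s^*$. Thus $s_\delta\in H$ for unboundedly many $\delta\in B$. If such a $\delta$ is erasing, then $u_\delta$ is absorbing.

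Suppose that such a $\delta$ is correcting. Write $u=u_\delta$ and $w=u^{\langle\eta\rangle}$, and take $G$ with $wuG\ne uG$. Let $G'=u[\eta]\,\widehat u\,uG$. Then $uG'=wuG\neq uG$, whereas by \ref{stack}(1)
\[u_{\delta+1}G'=w^\omega wuG=w^\omega uG=u_{\delta+1}G.\]
So $E_\delta\neq E_{\delta+1}$, and this happens for only boundedly many $\delta$.
\end{proof}

\section{The Forcing}

A condition will contain a main gauge $U_*$ on $\Delta$, which approximates the measure. It will also promise that a word $u_\theta$ leads into $U_*$ from every input. The freedom in the input is what allows us to refine $U_*$.

The gauges from which $u_\theta$ draws have to be refined as well. They are $\star$-products of auxiliary gauges, for which promises of the same kind are made, and so on. This regress is cut off after $\ell(j)$ steps in the column that serves the label $j$. Each refinement will cost one step, and we require $\ell(j)\to\infty$.

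\begin{definition}\label{forcing}
We define the forcing notion $\bP$ in $W$.
\medskip

\noindent{\bf A condition} $p$ belongs to $L[x]$ for some real $x$, and consists of the following data.
\begin{enumerate}
\item[(a)] An ordinal $\theta<\kappa$ and a function $\ell:\omega\to\omega$ with $\ell(j)\le j$ and $\ell(j)\to\infty$. A port is \emph{fresh} if it is a successor ordinal greater than $\theta$. We put $n(j,\xi)=j$ if $\xi$ is fresh, and $n(j,\xi)=\ell(j)$ otherwise.
\item[(b)] A gauge $U_*$ on $\Delta$. For every $j$ we identify the index $(j,0)$ with $*$.
\item[(c)] For every $j$, the gauges of \emph{column $j$}, namely
\begin{itemize}
\item $U_{j,d}$ on $\Delta$, for $1\le d\le\ell(j)$;
\item $A_{j,d,\xi,i}$ on $X_\xi$, for $0\le d<\ell(j)$, $\xi<\kappa$ and $0\le i\le n(j,\xi)$.
\end{itemize}
\end{enumerate}
The \emph{machines} of $p$ are $*$ and the pairs $(j,d)$ with $1\le d<\ell(j)$. Their sources are
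\[\sigma_{j,d}(\xi,t)=A_{j,d,\xi,0}\quad(d\geq 1),\qquad\sigma_*(\xi,t)=A_{j(t),0,\xi,0},\]
where $j(t)$ is the least $j\ge t$ with $\ell(j)>0$. So $j(t)=t$ for all large $t$. We demand:
\begin{enumerate}
\item[(R1)] for every machine $e$ and every $g\in U_e$, we have $u_\theta g=0$ for the source $\sigma_e$;
\item[(R2)] $[U_{j,d+1},A_{j,d,\xi,i+1}]g=0$ whenever $d<\ell(j)$, $i<n(j,\xi)$ and $g\in A_{j,d,\xi,i}$;
\item[(R3)] $U_{j,d}$ refines $A_{j,d,\xi,j}$ whenever $d<\ell(j)$ and $\xi$ is fresh.
\end{enumerate}

\noindent{\bf The order} is given by: $q\le p$ if and only if $\theta^q\ge\theta^p$, $U^q_*$ refines $U^p_*$, and for all but finitely many $j$,
\begin{enumerate}
\item[$(*)_j$] $\ell^q(j)\le\ell^p(j)$, and each gauge in column $j$ of $q$ refines the gauge of $p$ with the same index.
\end{enumerate}
\end{definition}

The forcing is non-empty. Take $\theta=0$, $\ell(j)=j$, and let each gauge consist only of the functions in \ref{gauge}(1b). These are convex, so the demands hold.

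\begin{proposition}\label{closed}
$\bP$ is $\sigma$-closed.
\end{proposition}

\begin{proof}
Let $\langle p_k:k<\omega\rangle$ be decreasing. By (S1) the sequence belongs to some $L[x]$, and we work there. Choose $k(j)\to\infty$ so slowly that, for all large $j$, we have $\ell^{p_{k(j)}}(j)\ge k(j)$ and $(*)_j$ holds between $p_{k(j)}$ and each $p_k$ with $k\le k(j)$. Take $\theta<\kappa$ above all $\theta^{p_k}$.

Let $\ell(j)=\ell^{p_{k(j)}}(j)$, and copy column $j$ from $p_{k(j)}$, omitting the indices which are no longer required. Let $U_*=\bigcup_kU_*^{p_k}$; it is a gauge because each term refines the earlier ones. Demands (R2) and (R3) are inherited. Demand (R1) follows from \ref{persist}(2), since the new source $\sigma_*$ refines each $\sigma_*^{p_k}$ at all large labels. The resulting condition is below every $p_k$.
\end{proof}

We call a condition \emph{complete in $N$}, or \emph{strong in $N$}, if it belongs to the model $N$ and all its gauges have this property in $N$.

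\begin{lemma}\label{balance}
Let $N=L[x]$ for a real $x\in W$, and let $q$ be complete in $N$. Let $\dot A$ be a $\bP$-name which is definable in $W$ from parameters in $N$, and let $r\in N$ be a real. Then $q$ decides ``$r\in\dot A$''.
\end{lemma}

\begin{proof}
Suppose not. By (S2) and (S3) there are, in $N$, two collapses of size less than $\kappa$ and conditions in them which force the following. The first adds a $p_0\le q$ which, in $W$, forces $r\in\dot A$. The second adds a $p_1\le q$ which, in $W$, forces $r\notin\dot A$. Choose in $W$ a filter $H_0\times H_1$, generic over $N$ for the product, containing these two conditions. By (S3) we get such $p_0\in N[H_0]$ and $p_1\in N[H_1]$. We will show that they are compatible.

\begin{claim}\label{union}
If a gauge $I$ is complete in $N$, and $I_i\in N[H_i]$ refines $I$ (for $i<2$), then $I_0\cup I_1$ is a gauge.
\end{claim}

\begin{proof}[Proof of the claim]
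Otherwise there are finite sums $g_i$ of members of $I_i$, rationals $\varepsilon,\Lambda>0$, and $(s_0,s_1)\in H_0\times H_1$ forcing that $\dot g_0+\dot g_1\ge3\varepsilon$ and that $\dot g_1$ is $\Lambda$-Lipschitz. Here $\dot g_i$ is a name in the $i$-th factor. In $N$, let
\[B_i=\{b:\mbox{some }s\le s_i\mbox{ forces }\dot g_i(b)<\varepsilon\}.\]
If $b_0\in B_0$ and $b_1\in B_1$, then some condition of the product forces $\dot g_1(b_0)>2\varepsilon$ and $\dot g_1(b_1)<\varepsilon$. So $\dist(B_0,B_1)\ge\varepsilon/\Lambda$.

On the other hand $\{g_i<\varepsilon\}\subseteq B_i$, so $\dist(\cdot,B_i)$ tends to $0$ along $I_i$. This function belongs to $N$, so it converges along $I$, necessarily to $0$. Thus both distance functions tend to $0$ along $I$, a contradiction.
\end{proof}

Let $\theta>\theta^{p_0},\theta^{p_1}$. Let $\ell(j)=\min(\ell^{p_0}(j),\ell^{p_1}(j))$ if $(*)_j$ holds for both $p_0\le q$ and $p_1\le q$, and let $\ell(j)=0$ otherwise. At each index required by $\ell$ and $\theta$, take the union of the two gauges. By Claim \ref{union} it is a gauge. Demands (R2) and (R3) hold by monotonicity, and (R1) holds by \ref{persist}(2). So we have a common extension of $p_0$ and $p_1$ in $N[H_0\times H_1]$, a contradiction.
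\end{proof}

The next proposition is where the second section is used.

\begin{proposition}\label{dense}
For every $p\in\bP$ and every real $x\in W$ there are a model $M=L[y]$, with $y\in W$ a real and $x\in M$, and a condition $q\le p$ which is strong in $M$.
\end{proposition}

\begin{proof}
The gauges $U^p_e$ are essentially sets of reals from one model $L[x']$, so they are countable in $L[\Gamma]$. By (S2) we may take $M=L[H]$ as in Lemma \ref{diamond}, such that $x,p\in M$ and all $U^p_e$ are countable in $M$. We work in $M$. The symbols $\theta,\ell,n(j,\xi)$ and the word ``fresh'' refer to $p$.

We will have $\ell^q(j)=\max(\ell(j)-1,0)$. So we consider only the columns with $\ell(j)\ge2$, and the new source of $*$ is read off from these columns. The \emph{columns of} a machine $(j,d)$ are column $j$ alone if $d\ge1$, and all columns under consideration if $d=0$.

\begin{claim}\label{machine}
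Let $e$ be a machine with second index $d$. Suppose that for each column $j$ of $e$ we are given a complete gauge $U_{j,d+1}$ refining $U^p_{j,d+1}$. Then for these $j$ there are complete gauges $A_{j,d,\xi,i}$ refining $A^p_{j,d,\xi,i}$ such that
\begin{equation}\label{chain}
A_{j,d,\xi,i}=U_{j,d+1}\star A_{j,d,\xi,i+1}\qquad\mbox{for }i<n(j,\xi).
\end{equation}
Moreover, there are $\theta_e\in(\theta,\kappa)$ and a strong gauge $U_e\supseteq U^p_e$ such that, for the resulting source of $e$, we have $u_{\theta_e}g=0$ for all $g\in U_e$.
\end{claim}

\begin{proof}[Proof of the claim]
It is enough to choose the last term $A_{j,d,\xi,n(j,\xi)}$ of each chain, as a complete gauge refining the old one. Then \eqref{chain} defines the other terms. They are complete by \ref{star}(2), and they refine the old ones by (R2). If $\xi$ is not fresh, choose the last terms arbitrarily. If $\xi$ is fresh, the last term will be a complete gauge $J_\xi\supseteq U^p_e$, the same in all columns of $e$. This is allowed by (R3).

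Enumerate all Lipschitz maps $F:\Delta\to\ell_2$ in a sequence of length less than $\kappa$. We choose $J_\xi$ by induction on $\xi$. The choice is arbitrary, except when $\xi=\delta+1$, where $\theta<\delta\in S$, the ordinal $\delta$ is erasing, $u_\delta$ is absorbing for the source constructed so far, and some $F$ has not yet been treated.

In that case we treat the first such $F$. By (R1) and \ref{persist}(2), $u_\delta g=0$ for all $g\in U^p_e$. Apply Proposition \ref{key} to $u_\delta$, $U^p_e$ and $V=\widehat{u_\delta}\,u_\delta F$, obtaining $z$, $\varphi_k$ and $K_k$. The sequence $\langle\varphi_k:k<\omega\rangle$ shows that
\[U^p_e\cup\{\dist(\cdot,K_k):k<\omega\}\]
is a gauge. Let $J_{\delta+1}$ be a complete gauge containing it. The functions $\dist(\cdot,K_k)$ are convex. By \ref{star}(1) they belong to every $A_{j,d,\delta+1,i}$, and therefore $\sD_{\delta+1}\dist(\cdot,K_k)=0$. Since $V$ is Lipschitz, it follows from the conclusion of \ref{key} that $\sD_{\delta+1}\|V-z\|=0$. Thus $u_{\delta+1}F=\sD_{\delta+1}V$ is the constant $z$.

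This defines a complete source. By Lemma \ref{diamond}, applied to it, every $F$ is treated at some stage. By \ref{persist}(1) there is $\theta_e\in(\theta,\kappa)$ such that $u_{\theta_e}F$ is constant for all Lipschitz $F:\Delta\to\ell_2$, and so also for all real Lipschitz functions. Let $U_e$ be the set of non-negative Lipschitz $g$ with $u_{\theta_e}g=0$. It contains $U^p_e$ by \ref{persist}(2), and it is a gauge by \ref{basic}(1).

To see that $U_e$ is strong, let $F$ be $1$-Lipschitz and let $z$ be the constant value of $u_{\theta_e}F$. By Lemma \ref{variance},
\[\big(u_{\theta_e}\|F-z\|^2\big)(b)\le4Q(b)\qquad\mbox{for all }b\in\Delta.\]
The left side is constant and the right side can be arbitrarily small. So $\|F-z\|^2\in U_e$.
\end{proof}

In each column choose a complete gauge $U_{j,\ell(j)}\supseteq U^p_{j,\ell(j)}$, and apply Claim \ref{machine} successively to $(j,d)$ for $d=\ell(j)-1,\dots,1$. Then apply it to $*$. Take $\theta^q<\kappa$ above all the ordinals $\theta_e$.

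For successor ports $\xi>\theta^q$, redefine the chains \eqref{chain}, starting from $A_{j,d,\xi,j}=U_{j,d}$. By (R2) and (R3) for $p$ they still refine the gauges of $p$, and the change does not affect $u_{\theta^q}$. Let $q$ consist of the gauges whose indices are required by $\ell^q$ and $\theta^q$. Demands (R2) and (R3) hold by construction, and (R1) holds by \ref{persist}(1). Clearly $q\le p$.

All gauges $U_e$ of $q$ come from the claim, so they are strong. Each gauge $A_{j,d,\xi,i}$ of $q$ is either $U_{j,d}$ or is given by \eqref{chain}, where $d+1\le\ell(j)-1$ and so $U_{j,d+1}$ is strong. By \ref{star}(3), $q$ is strong in $M$.
\end{proof}

\section{The model: a diffuse measure, and all sets measurable}

A condition which is strong in $M$ has a canonical complete extension in each random extension of $M$. We show that a single condition lies below these extensions for most random reals at once.

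\begin{proposition}\label{random}
Let $M=L[y]$ for a real $y\in W$, let $q$ be strong in $M$, and let $0<\varepsilon<1$. Then there are a compact set $C\subseteq2^\omega$ of measure greater than $1-\varepsilon$ and a condition $q^C\le q$ with the following property: for every $r\in C$ there is a condition $q^r$, complete in $M[r]$, such that $q^C\le q^r$.
\end{proposition}

\begin{proof}
Call a family $\mathcal E\in M$ of codes for Borel subsets of $2^\omega$ \emph{small} if the infimum of the measures of its members is $0$. In $L[\Gamma]$ there are only countably many small families, and almost all reals are random over $M$. Choose one member of each small family, so that the sum of their measures is less than $\varepsilon$. We obtain a compact set $C$, of measure greater than $1-\varepsilon$, such that
\begin{enumerate}
\item[$(\otimes)$] every $r\in C$ is random over $M$, and every small family has a member disjoint from $C$.
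\end{enumerate}

Let $L_\infty$ and $L_2$ be the spaces over $2^\omega$, computed in $M$. For $h\in L_\infty$ and $r$ random over $M$, the value $h(r)$ is well defined: evaluate any Borel representative coded in $M$. Let $B$ be either $C$ or $\{r\}$ with $r\in C$, and put
\[\|h\|_B=\sup_{r\in B}|h(r)|\le\|h\|_\infty.\]

Let $I$ be a gauge of $q$, on a space $X$. Every Lipschitz map $F:X\to L_\infty$ from $M$ is Lipschitz as a map into $L_2$. So it has an $L_2$-limit $z_F$ along $I$, and $z_F\in L_\infty$. Let $I^B$ be the set of all functions
\[b\mapsto\|F(b)-z_F\|_B\]
for such $F$. Let $q^B$ be obtained from $q$ by replacing each $I$ with $I^B$. By $\Sigma^1_1$-absoluteness, $q^B$ belongs to the model generated over $M$ by a code for $B$. Using maps $F$ whose values are constant functions, we see that $I\subseteq I^B$.

The set $I^B$ is a gauge. Indeed, given $F_1,\dots,F_n$ and a rational $\zeta>0$, the sets
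\[E_b=\Big\{r:\sum_i|F_i(b)(r)-z_{F_i}(r)|\ge\zeta\Big\},\qquad b\in X,\]
form a small family, because of the convergence in $L_2$. By $(\otimes)$ some $E_b$ is disjoint from $C$. For this $b$ we have $\|F_i(b)-z_{F_i}\|_B\le\zeta$ for all $i$.

\begin{claim}\label{uniform}
Consider a program from $M$ whose draws use gauges of $q$, assigned in $M$. Let $F\in M$ be a Lipschitz map from its terminal configurations to $L_\infty$, and let $z\in L_\infty$. Let $\val_F$ be computed in $M$, with values in $L_2$, and let $\val^B$ denote values computed with each $I$ replaced by $I^B$. Then
\[\val^B_{\|F-z\|_B}(\rho)\le\|\val_F(\rho)-z\|_B.\]
\end{claim}

\begin{proof}[Proof of the claim]
Apply \ref{basic}(1,3) to the functions $\langle F,h\rangle$, where $h\in L_2$ and $\|h\|_1\le1$. This shows that $\val_F$ is a Lipschitz map into $L_\infty$.

Now use induction on the rank. The terminal case and the moves are trivial. At a draw using the gauge $I$, the map $b\mapsto\val_F(T_b\rho)$ belongs to $M$, it is Lipschitz into $L_\infty$, and its limit along $I$ is $\val_F(\rho)$. So the function
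\[b\mapsto\|\val_F(T_b\rho)-\val_F(\rho)\|_B\]
is a member of $I^B$. Apply the inductive hypothesis to $T_b\rho$, use the triangle inequality, and take the upper limit along $I^B$.
\end{proof}

We check that $q^B$ is a condition. Each instance of (R1) or (R2) for $q$ says that, for a certain program, configuration $\rho$ and gauge $I$, we have $\val_g(\rho)=0$ for all $g\in I$. Let $F$ and $z_F$ be as in the definition of $I^B$. By \ref{basic}(2), $\val_{\|F-z_F\|_2}(\rho)=0$, and so $\val_F(\rho)=z_F$. By Claim \ref{uniform}, $\val^B_{\|F-z_F\|_B}(\rho)=0$. This is the same demand for $q^B$. In (R3), each $F$ has the same limit along the two gauges of $q$, so the two gauges of $q^B$ are equal.

Let $q^r=q^{\{r\}}$. Clearly $q^C\le q^r\le q$ for $r\in C$, and $q^r\in M[r]$. Let $f\in M[r]$ be a real Lipschitz function on $X$. It has a name which is forced to be bounded by $\Lambda$ and $\Lambda$-Lipschitz, for some $\Lambda<\omega$. Such a name is given by a Lipschitz map $F:X\to L_\infty$ in $M$, with $f(b)=F(b)(r)$. Then $|f-z_F(r)|\in I^{\{r\}}$, so $f$ converges along $I^{\{r\}}$. Thus $q^r$ is complete in $M[r]$.
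\end{proof}

\begin{theorem}\label{main}
Let $\mathbf G\subseteq\bP$ be generic over $W$. Then $W[\mathbf G]$ satisfies {\rm ZF+DC}, every set of reals in it is Lebesgue measurable, and it contains a diffuse measure.
\end{theorem}

\begin{proof}
Since $W$ satisfies DC and $\bP$ is $\sigma$-closed (by \ref{closed}), $W[\mathbf G]$ satisfies DC and has the same reals as $W$.

For $x\subseteq\omega$, the function $b\mapsto b(x)=\sum_{t\in x}b(t)$ is Lipschitz on $\Delta$. By Proposition \ref{dense} it converges along $U^p_*$ for some $p\in\mathbf G$. Stronger conditions give the same limit, which we call $m(x)$. Plainly $m$ is finitely additive, $0\le m\le1$ and $m(\omega)=1$. As $b(\{t\})\le\mesh(b)$, we have $m(\{t\})=0$. So $m$ is a diffuse measure.

Let $\dot A\in W$ be a name for a subset of $2^\omega$, definable from a real $x$ and ordinals. Let $p\in\bP$ and $0<\varepsilon<1$. By \ref{dense} there is $q\le p$ which is strong in a model $M$ containing $x$. Take $C$ and $q^C$ as in \ref{random}. For each $r\in C$, the condition $q^r$ decides ``$r\in\dot A$'', by Lemma \ref{balance} with $N=M[r]$. Therefore so does $q^C$. Hence $q^C$ forces that $\dot A\cap C$ is equal to the set
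\[\{r\in C:q^C\Vdash r\in\dot A\},\]
which belongs to $W$ and is measurable by (S1).

By genericity, for every $A\subseteq2^\omega$ in $W[\mathbf G]$ there are compact sets $C$ of measure arbitrarily close to $1$ such that $A\cap C$ is measurable. So $A$ is measurable. The statement for subsets of $\bR$ follows by using binary expansions.
\end{proof}

\begin{corollary}
The following theories are equiconsistent:
\begin{itemize}
\item {\rm ZFC} + there is an inaccessible cardinal;
\item {\rm ZF+DC} + every set of reals is Lebesgue measurable + there is a Banach limit.
\end{itemize}
\end{corollary}

\begin{proof}
An inaccessible cardinal is inaccessible in $L$, so Theorem \ref{main} applies. If $m$ is a diffuse measure, then
\[\langle x_k:k<\omega\rangle\mapsto\int\frac{x_0+\dots+x_n}{n+1}\,dm(n)\]
is a Banach limit. Conversely, by Shelah \cite{Sh84}, ZF+DC and the measurability of all sets of reals imply that $\omega_1$ is inaccessible in $L$.
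\end{proof}

\end{document}
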